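\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathcal R}
\newcommand{\Lb}{\underline L}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf Null pieces of the blow-up surface for the semilinear wave equation and the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the blow-up surface of solutions to the focusing wave equation with a power nonlinearity in $N\ge2$ space dimensions. For every Sobolev subcritical power, superconformal ones included, and for arbitrary data in the energy space, we show that this surface contains no $C^1$ null hypersurface, and that none of its null segments passes through a non-characteristic point. In particular, there is no locally naked singularity below the Sobolev exponent.\\
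That exponent is the exact threshold. For $N\ge3$ and a sequence of powers decreasing to it, we construct a smooth solution which tends to infinity at every point of a forward light cone. Such strong null singularities were not known to exist for this equation.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
This paper deals with the focusing semilinear wave equation in $N\ge2$ space dimensions:
\begin{equation}\label{equ}
\left\{
\begin{array}{l}
\partial_t^2u=\Delta u+|u|^{p-1}u,\\
(u,\partial_tu)(0)=(u_0,u_1),
\end{array}
\right.
\end{equation}
where $u$ is real-valued and $p>1$. The conformal and the Sobolev exponents are
\[
p_c=1+\frac4{N-1},\qquad p_S=1+\frac4{N-2}\quad(p_S=\infty\mbox{ if }N=2).
\]
When $p<p_S$, the problem is locally well posed in $H^1\times L^2(\R^N)$, and data with negative energy lead to blow-up (Levine \cite{Le}).

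\medskip

A singularity only affects its causal future, so the solution goes on elsewhere and has a maximal domain, as in general relativity. There, a central question is whether the boundary of the maximal domain may have null parts. Our purpose is to find out for which powers this happens for \eqref{equ}.

\medskip

For a solution which is not global, the maximal domain has the form
\[
D=\{(x,t)\;|\;0\le t<T(x)\},
\]
where $T:\R^N\to(0,\infty)$ is $1$-Lipschitz (see \cite{Al,KSV}). The graph $\Gamma$ of $T$ is the blow-up surface. A point $x_0$, or the point of $\Gamma$ above it, is \emph{non-characteristic} if for some $\delta_0<1$,
\begin{equation}\label{nonchar}
T(x)\ge T(x_0)-\delta_0|x-x_0|\quad\mbox{for $x$ near $x_0$.}
\end{equation}
We write $\RR$ for the set of such points. If $x\ne x'$ and $T(x')-T(x)=|x'-x|$, then the segment from $(x,T(x))$ to $(x',T(x'))$ lies in $\Gamma$. We call it a \emph{null segment}, and we say that it \emph{starts} at $x$ and \emph{ends} at $x'$. A \emph{null piece} of $\Gamma$ is the part lying over a non-empty open set on which $T$ is $C^1$ and $|\nabla T|=1$.

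\bigskip

In one space dimension, $\Gamma$ has no null segment. Indeed, Merle and Zaag proved that $\RR$ is open, that $T$ is $C^1$ on $\RR$, and that the remaining points are isolated \cite{MZ08,MZ12a,MZ12b}. Earlier, Caffarelli and Friedman \cite{CF} had obtained a $C^1$ spacelike surface for $N\le3$, under sign and monotonicity conditions on the data.

\bigskip

For $N\ge2$ and $p<p_S$, much less is available.\\
When $p\le p_c$, the blow-up rate at non-characteristic points is that of the ODE \cite{MZ03,MZ05a,MZ05b}. The shape of $\Gamma$ has been described for radial solutions away from the origin \cite{MZ11} and, when $p<p_c$, near points with the ODE profile \cite{MZ15}.\\
When $p_c<p<p_S$, the Lyapunov functional of Antonini and Merle \cite{AM} is lost. Upper bounds in light cones are due to Killip, Stovall and Vi\c san \cite{KSV} and to Hamza and Zaag \cite{HZ13,HZ24}. They are not believed to be sharp (see the survey \cite{Z}).\\
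On the constructive side, smooth spacelike surfaces occur locally as blow-up surfaces (Cazenave, Martel and Zhao \cite{CMZ}), and they are stable (Kadar and Li \cite{KL}).

\bigskip

For $p\ge p_S$, null pieces do occur. For the type II solutions of Krieger, Schlag and Tataru \cite{KST} and the self-similar solutions of Glogi\'c and Sch\"orkhuber \cite{GS}, $\Gamma$ is locally the forward light cone of an isolated singular point. Such singularities are called \emph{locally naked}; see Kadar and Kehrberger \cite{KK} for their stability. In these examples the solution can be continued across the cone, which is a Cauchy horizon. Kadar and Li \cite[Section 1.1]{KL} list null parts among the a priori possibilities for $\Gamma$, and they note that no stronger null singularity is known for \eqref{equ}.

\bigskip

This leaves two questions. Can $\Gamma$ have a null piece when $p<p_S$? Can a solution with smooth data blow up along a null piece? The answer to the first is no, and the answer to the second is yes. Throughout the paper, we set
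\begin{equation}\label{defnu}
a=\frac2{p-1},\qquad \nu=N-1-2a,
\end{equation}
so that $p=p_c$ means $\nu=0$ and $p=p_S$ means $\nu=1$. Our results read as follows:

\begin{thm}[Absence of null pieces below the Sobolev exponent]\label{th1}
Let $N\ge2$ and $1<p<p_S$. Let $u$ be any blow-up solution of \eqref{equ} with data in $H^1\times L^2(\R^N)$.\\
{\bf (A) (Null segments)}. No null segment of $\Gamma$ contains a non-characteristic point. Two null segments with different directions never start at the same point.\\
{\bf (B) (Null pieces)}. The surface $\Gamma$ has no null piece.\\
{\bf (C) (No isolated singularity)}. The set $\RR$ has no isolated point.
\end{thm}

\begin{thm}[A light cone as a blow-up surface above the Sobolev exponent]\label{th2}
Let $N\ge3$.\\
{\bf (A) (Blow-up along the cone)}. There is a sequence $p_k>p_S$ with $p_k\to p_S$ such that for $p=p_k$, the equation in \eqref{equ} has a positive, radial, self-similar $C^\infty$ solution in $\{t<|x|\}$ which satisfies
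\begin{equation}\label{nullrate}
(|x|^2-t^2)^{\frac1{p-1}}\,u(x,t)\to\big(a(N-1-a)\big)^{\frac1{p-1}}\quad\mbox{as }\frac t{|x|}\to1.
\end{equation}
{\bf (B) (Cauchy horizons)}. For every $p$ with $p_S<p<1+\frac4{N-3}$ (every $p>5$ if $N=3$), there is a positive, radial, self-similar $C^\infty$ solution in $\{t<|x|\}$ such that $|x|^au$ is bounded in $\{|t|<|x|\}$.\\
In both cases $u(0,t)\to\infty$ as $t\to0$. Hence, with initial time $t=-1$, the blow-up surface is $\{t=|x|\}$.
\end{thm}

\begin{nb}
Theorem \ref{th1} assumes no symmetry, no sign, and nothing on the blow-up rate or profile. In part (B), nothing is assumed on $u$ near the null piece, so Cauchy horizons and singular null pieces are both excluded.
\end{nb}
\begin{nb}
A local minimum of $T$ belongs to $\RR$, and the local energy is unbounded near every point of $\RR$ (see Proposition \ref{proplow}). Thus a first singularity is never isolated in $\Gamma$ when $p<p_S$. This may be compared with the complete blow-up theorem of Baras and Cohen \cite{BC} for the subcritical heat equation.
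\end{nb}
\begin{nb}
For $N=3$, the two theorems and \cite{KST} show that null pieces occur if and only if $p\ge5$.
\end{nb}
\begin{nb}
By \eqref{nullrate}, $u^p$ is not integrable near any point of the cone, so $u$ has no continuation, even as a distributional solution. Cutting off the data outside a large ball gives $C_c^\infty$ data, and does not affect a given bounded part of the cone. In the region $t<0$, profiles such as those of part (B) are known from Bizo\'n, Maison and Wasserman \cite{BMW} and from Dai and Duyckaerts \cite{DD}. What we add there is their continuation up to the forward cone.
\end{nb}
\begin{nb}
Theorem \ref{th1} does not exclude a null segment which starts at a characteristic point, nor an open set where $|\nabla T|=1$ almost everywhere and $T$ is nowhere $C^1$. We do not know whether these can occur for $p_c<p<p_S$.
\end{nb}

The rest of the paper has five sections:\\
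- In Section \ref{secpre}, we recall the Cauchy theory and prove a lower bound on the solution, valid in every Lorentz frame.\\
- In Section \ref{secnc}, we prove part (A) of Theorem \ref{th1}. A null segment gives a bound on the derivative of $u$ along it. For $p<p_S$, this bound forces the rescaled solutions to vanish in the limit.\\
- In Section \ref{secflat}, we show that almost no generator of a null hypersurface can start away from a focal point. The lower bounds at the starting points would add up to more than an upper bound allows.\\
- In Section \ref{secgeo}, we use part (A) to find many such generators in any null piece, and we complete the proof of Theorem \ref{th1}.\\
- In Section \ref{seccons}, we prove Theorem \ref{th2} by shooting with respect to the power $p$.

\begin{nb}
Several tools come from earlier work. The moving cones of Lemma \ref{lemcone} are due to Merle and Zaag \cite[Section 4.1]{MZ18}. So is the idea of comparing a lower bound at the start of a null segment with an upper bound coming from its end, which they apply to one subconformal solution in the plane. Lemma \ref{lemflux} is a weighted form of the dilation identity used in \cite{AM,KSV,HZ13}. The combination of the energy and virial identities goes back to \cite{Le}. The monotone quantity \eqref{defH} is a form of the function of Kavian and Weissler \cite{KW}, also used in \cite{BMW}.
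\end{nb}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Cauchy theory and a lower bound in every Lorentz frame}\label{secpre}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
From here to the end of Section \ref{secgeo}, $u$ is as in Theorem \ref{th1}, so that $\nu<1$. We write $J^-(P)$ for the closed backward light cone with vertex $P$, and $I^-(P)$ for its interior. The Minkowski product is $\langle(x,t),(x',t')\rangle=x\cdot x'-tt'$, with matrix $g$. We set $\mathring D=D\cap\{t>0\}$ and
\begin{gather*}
|\partial u|^2=|\nabla u|^2+(\partial_tu)^2,\qquad Q=\langle\partial u,\partial u\rangle=|\nabla u|^2-(\partial_tu)^2,\qquad F=\frac{|u|^{p+1}}{p+1},\\
e(u)=|\partial u|^2+|u|^{p+1},\qquad K=\{(x,t)\;|\;-2\le t\le-1,\ |x|\le|t|\}.
\end{gather*}

\subsection{Classical facts}
By a solution we mean one which is locally continuous in time with values in $H^1\times L^2$, and which belongs to $L^q_{loc}$ in space-time, where $q=\frac{N+1}2\max(p-1,\frac4{N-1})$. We use three standard consequences of the Strichartz estimates (see \cite{GV,LS} and \cite[Section 2]{KSV}).

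\medskip

\noindent{\bf (F1) Invariance and continuation}. Let $r>0$ and let $\Lambda$ be a Lorentz transformation preserving the time orientation. Then
\begin{equation}\label{defv}
v(z)=r^au(P+r\Lambda z)
\end{equation}
is again a solution. Let $B\subset\mathring D$ be a closed ball of a spacelike hyperplane. If the Cauchy data of $u$ on $B$ generate a solution in the open future cone with basis $B$, then this cone lies in $D$. (Uniqueness in light cones and persistence of $H^1$ regularity only require the $L^q$ norm, which is Lorentz invariant.)

\medskip

\noindent{\bf (F2) Weakly small data}. For every $A>0$ there is $\eps>0$ with the following property. Data supported in $\{|x|\le4\}$, of size at most $A$ in $H^1\times L^2$ and at most $\eps$ in $L^2\times H^{-1}$, generate a solution on the time interval $[0,3]$. (By interpolation, such data are small in $H^s\times H^{s-1}$ for any given $s<1$.)

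\medskip

\noindent{\bf (F3) Two identities}. Let $\TT_{\alpha\beta}=\partial_\alpha u\,\partial_\beta u-g_{\alpha\beta}(\frac12Q-F)$. If the vector field $Y$ and the function $\psi$ are Lipschitz with compact support in $\mathring D$, then
\begin{gather}
\iint\TT^{\alpha\beta}\partial_\alpha Y_\beta=0,\label{stress}\\
\iint\psi\,(Q-|u|^{p+1})+u\langle\partial u,\partial\psi\rangle=0.\label{virial}
\end{gather}
For the function \eqref{defv} with $\Lambda$ the identity, note that
\begin{equation}\label{scal}
\iint_Ke(v)=r^{-\nu}\iint_{P+rK}e(u).
\end{equation}

\subsection{A lower bound at initial points}
We call $P=(x_0,T(x_0))$ an \emph{initial point} if no null segment ends at $P$. Equivalently,
\begin{equation}\label{initial}
T(x)>T(x_0)-|x-x_0|\quad\mbox{for all }x\ne x_0.
\end{equation}
Non-characteristic points are initial. Since $T>0$, every null segment can be prolonged downwards to a maximal one. The start of a maximal segment is initial, because a broken null line in $\Gamma$ would contradict the Lipschitz bound.

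\begin{prop}[Lower bound at initial points]\label{proplow}
For every $A>0$ there is $\eps(A)>0$ with the following property. Let $P$ be an initial point, and let $v$ be given by \eqref{defv}, with $P+r\Lambda K\subset\{t>0\}$. Then
\[
\iint_Ke(v)\le A\quad\Longrightarrow\quad\iint_Kv^2\ge\eps(A).
\]
\end{prop}
\begin{proof}
Suppose that some sequence $v_n$ of such functions satisfies $\iint_Ke(v_n)\le A$ and $\iint_Kv_n^2\to0$. By \eqref{initial}, each $v_n$ is a solution in a neighborhood of $K$. We can therefore choose $t_n\in[-2,-\frac32]$, and then $R_n\in(|t_n|,|t_n|+\frac1n)$, such that the closed ball $\{|x|\le R_n,\ t=t_n\}$ lies in the domain of $v_n$ and
\[
\int_{|x|<R_n}e(v_n)(x,t_n)\,dx\le3A.
\]
We may assume that $t_n\to t_\infty$.

Let $\varphi\in C_c^\infty(\{|x|<|t_\infty|\})$ and $y_n(t)=\int v_n(x,t)\varphi(x)dx$. Consider an interval $[t_n,t_n+c]$, where $c>0$ depends only on $\varphi$. There, $y_n\to0$ in $L^2$, and the equation shows that $y_n''$ is bounded in $L^{1+1/p}$. Hence $y_n(t_n)\to0$ and $y_n'(t_n)\to0$.

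Now extend the data $(v_n,\partial_tv_n)(t_n)$ from $\{|x|<R_n\}$ to data supported in $\{|x|\le4\}$, using the dilates of a fixed extension operator. The extended data are bounded in $H^1\times L^2$ and tend weakly to $0$. They therefore tend to $0$ in $L^2\times H^{-1}$. By (F2) and (F1), for $n$ large the open cone with basis $\{|x|\le R_n,\ t=t_n\}$ lies in the domain of $v_n$. This cone contains the origin, which corresponds to a point of $\Gamma$. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-characteristic points lie on no null segment}\label{secnc}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The proof of part (A) of Theorem \ref{th1} takes three subsections:\\
- In Section \ref{subflux}, we bound the derivative of $u$ along the generators of any backward light cone.\\
- In Section \ref{subflat}, we give a scale invariant bound for solutions defined under a nearly flat cone.\\
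- In Section \ref{subA}, we reduce to that situation by a Lorentz boost, and we conclude.

\subsection{A bound along the generators of a light cone}\label{subflux}
\begin{lem}[A weighted flux bound]\label{lemflux}
Let $P\in\Gamma$, $\gamma>\max(0,-\frac\nu2)$ and $c=\frac{N-1}2+\gamma$. Set $z=(x,t)-P$, $\sigma=-\langle z,z\rangle$ and $S=z^\alpha\partial_\alpha$. Then for every $t_1>0$,
\[
\iint_{I^-(P)\cap\{t>t_1\}}\sigma^{\gamma-1}(Su+cu)^2<\infty.
\]
\end{lem}
\begin{proof}
Decreasing $t_1$, we may assume that $J^-(P)\cap\{0\le t\le t_1\}\subset D$. Fix a smooth function $\chi(t)\ge0$, equal to $0$ for $t\le t_1/2$ and to $1$ for $t\ge t_1$. We first lower the vertex by a small amount $\tau>0$, so that the closed cone lies in $D$.

For $\eps\in(0,1)$, define functions of $\sigma\ge0$ by
\[
h(0)=0,\qquad h'(\sigma)=\gamma\max(\sigma,\eps)^{\gamma-1},\qquad\psi=\tfrac{N-1}2h+\sigma h',
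\]
and extend $h$ and $\psi$ by $0$ outside the backward cone. Below, the integrals are over that cone, and the terms $O(1)$ are bounded uniformly in $\eps$ and $\tau$. Since $\partial_\alpha(hz_\beta)=hg_{\alpha\beta}-2h'z_\alpha z_\beta$, we have
\[
\TT^{\alpha\beta}\partial_\alpha(hz_\beta)=-2h'(Su)^2-\psi Q+2(\psi+h)F.
\]
Adding \eqref{stress} with $Y=\chi hz$ and \eqref{virial} with the function $\chi\psi$, we get
\begin{equation}\label{id1}
\iint\chi\Big[2h'(Su)^2+2\psi'uSu+(p-1)\big(\sigma h'+\tfrac\nu2h\big)F\Big]=O(1).
\end{equation}
Next, $z$ is tangent to the boundary of the cone, and $\dv(h'z)=2\psi'$. Therefore
\begin{equation}\label{id2}
\iint\chi\big[2h'uSu+2\psi'u^2\big]=-\iint h'u^2S\chi=O(1).
\end{equation}
The last bound uses $\gamma>0$ and the trace inequality $\int_{|x-x_0|=R}f^2\le C\|f\|^2_{H^1(\R^N)}$, which is uniform in $R$.

Add $c$ times \eqref{id2} to \eqref{id1}. The quadratic terms combine into $2(h'Su+\psi'u)(Su+cu)$. Where $\sigma>\eps$, we have $\psi'=ch'$, and this expression equals $2h'(Su+cu)^2$. Where $\sigma<\eps$, we have $\psi'=(c+1-\gamma)h'$, and it is at least $-(1-\gamma)^2h'u^2$.

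At a time distance $s$ from the vertex, the set $\{0<\sigma<\eps\}$ is a shell of thickness at most $\min(s,\eps/s)$. For fixed $\tau$, the trace inequality thus gives
\[
\iint_{\sigma<\eps}\chi h'u^2=O(\eps^\gamma|\log\eps|).
\]
Moreover, $\sigma h'+\frac\nu2h$ tends uniformly to $(\gamma+\frac\nu2)\sigma^\gamma\ge0$. Letting $\eps\to0$, we obtain $\iint\chi\sigma^{\gamma-1}(Su+cu)^2=O(1)$. Fatou's lemma allows us to let $\tau\to0$.
\end{proof}

\subsection{An upper bound under a nearly flat cone}\label{subflat}
\begin{lem}[A scale invariant bound]\label{lemup}
There is $\eta=\eta(N,p)\in(0,\frac12]$ with the following property. If $u$ is a solution in the intersection of $\{t<-\frac\eta2|x|\}$ with a neighborhood of the origin, then $\iint_{rK}e(u)\le Cr^\nu$ for all small $r>0$.
\end{lem}
\begin{proof}
Let $\theta=\frac{1-\nu}2>0$, $M=2a+3$ and $s=-t$. For small $\lambda>0$ and $s>0$, set
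\[
W=\Big(1-\frac{\lambda^2+\eta^2|x|^2}{s^2}\Big)_+,\qquad\phi=s^\theta W^M,\qquad
\omega=\partial_s\phi=s^{\theta-1}W^{M-1}\big(\theta W+2M(1-W)\big).
\]
Since $\theta\le2M$, we have
\[
\theta\le\frac\omega{s^{\theta-1}W^{M-1}}\le2M,\qquad|\nabla\phi|\le\frac{2M\eta}\theta\,\omega,\qquad|\partial\omega|\le\frac{C\omega}{sW}.
\]
Fix $b\in(\frac1{p+1},\frac12)$. Fix also a cut-off $\chi(s)\ge0$, equal to $1$ for $s\le s_1$ and to $0$ for $s\ge2s_1$, where $s_1$ is small and independent of $\lambda$. From \eqref{stress} with $Y=\chi\phi\,\partial_t$, subtract $b$ times \eqref{virial} with $\psi=\chi\omega$. This gives
\begin{multline*}
\iint\chi\omega\Big[(\tfrac12+b)(\partial_tu)^2+(\tfrac12-b)|\nabla u|^2+(b-\tfrac1{p+1})|u|^{p+1}\Big]\\
=\iint\chi\big[b\,u\langle\partial u,\partial\omega\rangle-\partial_tu\,\nabla u\cdot\nabla\phi\big]+O(1),
\end{multline*}
uniformly in $\lambda$. If $\eta$ is small, the term with $\nabla\phi$ is absorbed by the left-hand side. Since $\frac1{p+1}+\frac12+\frac1{2a+2}=1$, Young's inequality gives, for any $\eps>0$,
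\[
|u||\partial u||\partial\omega|\le\eps\,\omega\,e(u)+C_\eps\,\omega\,(sW)^{-2a-2}\le\eps\,\omega\,e(u)+C_\eps s^{\theta-2a-3}.
\]
On the support of $\omega$, we have $s\ge\lambda$ and $\eta|x|\le s$. As $\theta+\nu<1$, we deduce that
\[
\iint\chi\omega\,e(u)\le C+C\int_\lambda^{\infty}s^{\theta+\nu-2}ds\le C\lambda^{\theta+\nu-1}.
\]
On $2\lambda K$, we have $W\ge\frac12$, hence $\omega\ge\lambda^{\theta-1}/C$. The lemma follows with $r=2\lambda$.
\end{proof}

\subsection{Proof of part (A) of Theorem \ref{th1}}\label{subA}
Assume that a null segment contains a non-characteristic point $P_0$. Since $P_0$ is initial, the segment starts there. After a translation and a rotation, $P_0=0$ and the segment ends at $P_1=(\ell e_1,\ell)$ for some $\ell>0$. Write $x=(x_1,x')$ and
\[
\xi=x_1-t,\qquad\zeta=-x_1-t,\qquad L=\partial_t+\partial_{x_1}.
\]

{\bf Step 1: A boost which flattens the cone}. The set $I^-(P_1)$ is given by $\xi>0$ and $\xi(2\ell+\zeta)>|x'|^2$. Using also \eqref{nonchar}, we see that near the origin, $D$ contains the two sets
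\begin{equation}\label{twosets}
\{\xi>|x'|^2/\ell\}\qquad\mbox{and}\qquad\{|\xi|+|x'|<c_0\zeta\},
\end{equation}
where $c_0=\frac{1-\delta_0}2$. Fix $\mu>0$ with $\mu^2+2\mu/\eta<c_0$, and consider the boost $(\xi,\zeta,x')\mapsto(\xi/\mu,\mu\zeta,x')$.

Take a point near the origin whose new coordinates satisfy $t<-\frac\eta2|x|$. Then $\xi/\mu+\mu\zeta>\eta|x'|$. If this point is not in the first set of \eqref{twosets}, then $\xi\le|x'|^2/\ell\le\frac12\mu\eta|x'|$. It follows that $\mu\zeta>\frac\eta2|x'|$ and $|\xi|<\mu^2\zeta$, so the point is in the second set.

From now on we use the new frame, in which $P_1$ has the same form with another $\ell$. Set $v_r(z)=r^au(rz)$. By Lemma \ref{lemup} and \eqref{scal},
\begin{equation}\label{typeI}
\iint_{RK}e(v_r)\le CR^\nu\quad\mbox{whenever $rR$ is small.}
\end{equation}
Along a sequence $r\to0$, $v_r$ thus converges to some $v$, weakly in $H^1_{loc}(I^-(0))$ and strongly in $L^2(K)$. Moreover, $\iint_{RK}|v|^{p+1}\le CR^\nu$ for all $R>0$.

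\medskip

{\bf Step 2: The limit is constant along $L$}. Since $\nu<1$, we can choose $\gamma$ with
\[
\max(0,-\tfrac\nu2)<\gamma<1-\nu.
\]
We apply Lemma \ref{lemflux} at $P_1$, noting that its integral is Lorentz invariant. Let $z$ vary in a compact set $K'\subset I^-(0)$, on which $\xi$ is bounded below by a positive constant. At the point $rz$, we have $\sigma=2\ell r\xi+O(r^2)$ and
\[
Su+cu=r^{-a-1}\big(-\ell Lv_r+r(z^\alpha\partial_\alpha v_r+cv_r)\big)(z).
\]
Therefore
\[
\iint_{K'}\big(-\ell Lv_r+r(z^\alpha\partial_\alpha v_r+cv_r)\big)^2\le Cr^{1-\gamma-\nu}\to0.
\]
With \eqref{typeI}, this shows that $Lv=0$ in $I^-(0)$.

\medskip

{\bf Step 3: Conclusion}. Let $B$ be a closed ball in $I^-(0)$. For $R$ large, $RK$ contains at least $R/C$ disjoint translates of $B$ in the direction $-L$. Hence $R\iint_B|v|^{p+1}\le CR^\nu$, and $v=0$ because $\nu<1$. Thus $\iint_Kv_r^2\to0$ while $\iint_Ke(v_r)$ stays bounded. This contradicts Proposition \ref{proplow}, and the first assertion of (A) is proved.

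For the second one, suppose that $T(x_0+\ell\omega_i)=T(x_0)+\ell$ for two distinct unit vectors $\omega_1$ and $\omega_2$. The Lipschitz bound gives
\[
T(x_0+h)\ge T(x_0)+\omega_i\cdot h-\frac{|h|^2}{2\ell},\qquad i=1,2.
\]
Average these two inequalities. As $|\omega_1+\omega_2|<2$, we get $x_0\in\RR$, which contradicts the first assertion. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Null hypersurfaces away from focal points}\label{secflat}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $\Sigma\subset\R^N$ be the graph of a $C^2$ function $h$ defined on an open ball of $\R^{N-1}$. Let $n(y)$ be its upward unit normal at $y\in\Sigma$, and let $\kappa(y)$ be the largest eigenvalue of $dn(y)$. We assume that for some $t_2>0$ and $c>0$,
\begin{equation}\label{hyp}
T\ge t_2\mbox{ on }\Sigma,\qquad T>t_2\mbox{ on }\{h(x')<x_N<h(x')+c\},
\end{equation}
where now $x=(x',x_N)$. For $\tau\le t_2$, set
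\begin{equation}\label{defX}
X(y,\tau)=y-(t_2-\tau)n(y),\qquad t_*(y)=\inf\{\tau\le t_2\;|\;T(X(y,\tau))=\tau\}.
\end{equation}
We always have $T(X(y,\tau))\ge\tau$. If $t_*(y)<t_2$, equality holds exactly for $\tau\in[t_*(y),t_2]$. In that case the ray carries a null segment, which starts at the initial point
\[
P_y=\big(X(y,t_*(y)),t_*(y)\big).
\]
The function $t_*$ is lower semicontinuous. The goal of this section is the following statement:

\begin{prop}[Almost no generator starts before focusing]\label{propflat}
Under \eqref{hyp}, the set
\[
E=\{y\in\Sigma\;|\;t_*(y)<t_2\mbox{ and }(t_2-t_*(y))\kappa(y)<1\}
\]
has zero $(N-1)$-dimensional measure.
\end{prop}

We assume that $E$ has positive measure. Section \ref{subcoord} sets up coordinates, Section \ref{subupper} gives an upper bound, and Section \ref{subcontra} reaches a contradiction.

\subsection{Null coordinates}\label{subcoord}
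Choose a density point $y_1\in E$ at which $t_*$ is approximately continuous, and set $t_1=t_*(y_1)$. Let $B_\rho$ be the set of points of $\Sigma$ whose projection on $\R^{N-1}$ is within $\rho$ of that of $y_1$.

By definition of $E$, the differential of $X$ is invertible at $(y_1,t_1)$. Denote the local inverse by $x\mapsto(y(x),\vartheta(x))$. Since $\partial_\tau X=n$ and $\partial_yX\perp n$, we have $\nabla\vartheta=n(y(x))$. Thus $\vartheta$ is $C^2$, $|\nabla\vartheta|=1$ and $\vartheta\le T$. We introduce
\begin{gather*}
\delta=\vartheta(x)-t,\qquad\beta=\vartheta(x)+t-2t_1,\\
L=\partial_t+\nabla\vartheta\cdot\nabla,\qquad\Lb=\partial_t-\nabla\vartheta\cdot\nabla,\qquad\np=\nabla-\nabla\vartheta\,(\nabla\vartheta\cdot\nabla).
\end{gather*}
Then $L\delta=\Lb\beta=0$, $L\beta=-\Lb\delta=2$ and $\np\delta=\np\beta=0$. Also, $Q=|\np u|^2-Lu\,\Lb u$, and $dx\,dt$ is comparable to $d\delta\,d\beta\,dy$. For a Lipschitz function $A$, a direct computation gives
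\begin{equation}\label{nullid}
\TT^{\alpha\gamma}\partial_\alpha(AL)_\gamma=-\tfrac12(\Lb A)(Lu)^2-\tfrac12(LA)\big(|\np u|^2-2F\big)+Lu\,\np A\cdot\np u+A\mathcal E.
\end{equation}
Here $\mathcal E=\TT^{ij}\partial_{ij}\vartheta$. Since $\nabla^2\vartheta\,\nabla\vartheta=0$, it satisfies
\begin{equation}\label{curv}
|\mathcal E|\le C\big(|\np u|^2+|Lu||\Lb u|+|u|^{p+1}\big).
\end{equation}
Identity \eqref{nullid} also holds with $L$ and $\Lb$ exchanged and $\mathcal E$ replaced by $-\mathcal E$.

Two consequences of this setting will be used. First, let $\mathcal K\subset\mathring D$ be a compact subset of the coordinate patch. Use \eqref{stress} and \eqref{nullid} with $A=\chi\max(-1,\min(1,\delta/\lambda))$, where $\chi\ge0$ is a cut-off equal to $1$ on $\mathcal K$. This gives
\begin{equation}\label{regflux}
\iint_{\mathcal K\cap\{|\delta|\le\lambda\}}(Lu)^2\le C_{\mathcal K}\lambda.
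\end{equation}
Second, for small $\ell>0$ we have $T(X(y,t_1-\ell/4))>t_1-\ell/4$ at $y=y_1$, and hence for $y$ near $y_1$. So there is $\rho(\ell)>0$ such that for $\rho\le\rho(\ell)$,
\begin{equation}\label{regpast}
\{y(x)\in\overline{B_{4\rho}},\ \ 0\le\delta\le\ell,\ \ -5\ell\le\beta\le-\ell/2\}\mbox{ is a compact subset of }\mathring D.
\end{equation}

\subsection{An upper bound near the hypersurface}\label{subupper}
For $0<\lambda<\ell$, we define
\begin{gather*}
e_{\ell,\lambda}=\frac\ell\lambda(Lu)^2+\frac\lambda\ell(\Lb u)^2+|\np u|^2+|u|^{p+1},\\
\mathcal Q(\ell,\lambda,\rho)=\{\lambda/2\le\delta\le8\lambda,\ \ |\beta|\le3\ell,\ \ y(x)\in B_{2\rho}\}.
\end{gather*}

\begin{lem}[Upper bound in a thin layer]\label{lemlayer}
There are $\ell_0>0$ and $C>0$ such that for all $\ell\le\ell_0$ and $\rho\le\rho(\ell)$,
\[
\limsup_{\lambda\to0}\;(\ell\lambda)^a\iint_{\mathcal Q(\ell,\lambda,\rho)}e_{\ell,\lambda}\le C\rho^{N-1}.
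\]
\end{lem}
\begin{proof}
{\bf Step 1: A cut-off}. Add to $h$ a smooth function which vanishes on the projection of $\overline{B_{2\rho}}$ and is positive elsewhere. Take it so small in $C^2$ that the coordinates of Section \ref{subcoord} persist, with bounds at most doubled. Nothing changes over $B_{2\rho}$. By \eqref{hyp}, $T>t_2$ at the points of $\Sigma$ which have moved, so the rays issued from them stay in $D$. In particular, \eqref{regpast} still holds.

Let $\chi\ge0$ be a Lipschitz function of $(\delta,\beta,y)$, supported in $\{\delta\le\ell,\ \beta\ge-4\ell,\ y\in B_{4\rho}\}$ and equal to $1$ on $\{\delta\le\ell/2,\ \beta\ge-3\ell,\ y\in B_{3\rho}\}$. By the above,
\begin{equation}\label{suppchi}
\mathrm{supp}\,\partial\chi\cap\{\delta\ge0,\ \beta\le4\ell\}\mbox{ is a compact subset of }\mathring D.
\end{equation}

{\bf Step 2: The weight}. Note that $\frac2{p+1}=\frac a{a+1}$. Choose $b$ with $\frac a{a+1}<b<\sqrt{\frac a{a+1}}$. Then choose $k\in(1,a+1)$ close to $a+1$, and $M\ge a+3$ large, so that
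\begin{equation}\label{det}
b^2<\Big(1-\frac1k\Big)\Big(1-\frac1M\Big).
\end{equation}
Set $j=a+2$, $\lambda'=\lambda/4$, $w=4\ell-\beta$, and
\[
f(\delta)=(\delta-\lambda')_+^{k+j}\,\delta^{-j},\qquad G(w)=w_+^M,\qquad\Phi=fG,\qquad\mu_1=\frac{f'}f,\qquad\mu_2=\frac{G'}G=\frac Mw.
\]
For $\delta>\lambda'$, we have
\[
\frac1{\mu_1}=\frac{\delta(\delta-\lambda')}{k\delta+j\lambda'}\le\delta,\qquad
\Big(\frac1{\mu_1}\Big)'=\frac{k\delta^2+2j\lambda'\delta-j\lambda'^2}{(k\delta+j\lambda')^2}\in\Big[0,\frac1k\Big].
\]
It follows that
\begin{equation}\label{propf}
\Big(1-\frac1k\Big)f\mu_1^2\le f''\le f\mu_1^2,\qquad f'\le C\delta^{k-1},\qquad f\mu_1^{a+2}\le C\delta^{k-a-2}.
\end{equation}
Also, $G''=(1-\frac1M)G\mu_2^2$.

\medskip

{\bf Step 3: The estimate}. From \eqref{stress} with $Y=\chi(f'G\,L+fG'\,\Lb)$, subtract $b$ times \eqref{virial} with $\psi=2\chi f'G'$. By \eqref{suppchi} and \eqref{propf}, the terms containing $\partial\chi$ are bounded by a constant $C_{\ell,\rho}$ independent of $\lambda$. Using \eqref{nullid}, we get
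\begin{multline}\label{mainid}
\iint\chi\Big[f''G(Lu)^2+2bf'G'Lu\,\Lb u+fG''(\Lb u)^2+2f'G'\Big((1-b)|\np u|^2+\big(b-\tfrac2{p+1}\big)|u|^{p+1}\Big)\Big]\\
\le\iint\chi\Big[|f'G-fG'||\mathcal E|+2|u|\big(f''G'|Lu|+f'G''|\Lb u|\big)\Big]+C_{\ell,\rho}.
\end{multline}
By \eqref{det} and \eqref{propf}, the bracket on the left is at least $\mathcal P/C$, where
\[
\mathcal P=\Phi\Big[\mu_1^2(Lu)^2+\mu_2^2(\Lb u)^2+\mu_1\mu_2\big(|\np u|^2+|u|^{p+1}\big)\Big].
\]
On the support of $\chi\Phi$, we have $|f'G-fG'|\le\Phi\mu_1\mu_2(\mu_1^{-1}+\mu_2^{-1})\le9\ell\,\Phi\mu_1\mu_2$. By \eqref{curv}, the first term on the right is at most $C\ell\mathcal P$, and it is absorbed if $\ell_0$ is small. For the second term, we apply Young's inequality twice, using $\frac{p+1}{p-1}=a+1$:
\[
2|u|\Phi\mu_1\mu_2\big(\mu_1|Lu|+\mu_2|\Lb u|\big)\le\eps\mathcal P+C_\eps\Phi(\mu_1\mu_2)^2u^2\le2\eps\mathcal P+C_\eps\Phi(\mu_1\mu_2)^{a+2}.
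\]
Since $k<a+1$, the last bound in \eqref{propf} now gives
\[
\iint\chi\mathcal P\le C\rho^{N-1}\ell^{M-a-1}\int_{\lambda'}^\infty\delta^{k-a-2}d\delta+C_{\ell,\rho}\le C\rho^{N-1}\ell^{M-a-1}\lambda^{k-a-1}+C_{\ell,\rho}.
\]
On $\mathcal Q(\ell,\lambda,\rho)$ and for $\lambda$ small, we have $\chi=1$ and $\mathcal P\ge\lambda^{k-1}\ell^{M-1}e_{\ell,\lambda}/C$. Hence
\[
\iint_{\mathcal Q(\ell,\lambda,\rho)}e_{\ell,\lambda}\le C\rho^{N-1}(\ell\lambda)^{-a}+C_{\ell,\rho}\lambda^{1-k}.
\]
The lemma follows, because $k-1<a$.
\end{proof}

\subsection{Proof of Proposition \ref{propflat}}\label{subcontra}
We fix first $\ell\le\ell_0$, then $\rho\le\min(\rho(\ell),\rho(\ell_0))$, and finally $\lambda$, all small. The constants $C$ below are independent of these three parameters. By the choice of $y_1$, for $\rho$ small the set
\[
E_\rho=\{y\in E\cap B_\rho\;|\;|t_*(y)-t_1|\le\ell/8\}
\]
has measure at least $\rho^{N-1}/C$.

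\medskip

{\bf Step 1: Boosted cones at the starting points}. Let $y\in E_\rho$ and $r=\sqrt{\ell\lambda}$. Set $L_y=(n(y),1)$ and $\Lb_y=(-n(y),1)$. Choose a Lorentz transformation $\Lambda_y$ such that $r\Lambda_y$ sends $(e_1,1)$ to $\ell L_y$ and $(-e_1,1)$ to $\lambda\Lb_y$. Let
\[
v_y(z)=r^au(P_y+r\Lambda_yz),\qquad K_y=P_y+r\Lambda_yK.
\]
The points of $K_y$ are
\[
P_y-\tfrac{\ell\zeta}2L_y-\tfrac{\lambda\xi}2\Lb_y+(rz',0),\quad\mbox{where }\xi,\zeta\ge0,\ \ 2\le\xi+\zeta\le4,\ \ z'\perp n(y),\ \ |z'|^2\le\xi\zeta.
\]
We apply Taylor's formula to $\vartheta$ from the point with $z'=0$, at which $\nabla\vartheta=n(y)$. This gives, on $K_y$,
\begin{equation}\label{taylor}
\delta=\lambda\xi\,(1+O(\ell)),\qquad\beta=2(t_*(y)-t_1)-\ell\zeta+O(\ell\lambda),\qquad|y(x)-y|\le Cr.
\end{equation}
If $\zeta\le1$, then $\xi\ge1$ and the point lies in $\mathcal Q(\ell,\lambda,\rho)$. If $\zeta\ge1$, the point lies in $\mathcal K\cap\{\delta\le8\lambda\}$, where $\mathcal K$ is the compact set \eqref{regpast}. By \eqref{regflux},
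\begin{equation}\label{regpart}
\iint_{\mathcal K\cap\{\delta\le8\lambda\}}e_{\ell,\lambda}\le C_{\ell,\rho}.
\end{equation}

On $K_y$, the vector $n(y)-\nabla\vartheta$ is $O(r)$, and its component along $\nabla\vartheta$ is $O(r^2)$. Thus
\[
|L_yu-Lu|+|\Lb_yu-\Lb u|\le Cr|\np u|+Cr^2(|Lu|+|\Lb u|).
\]
Similarly, the part of $\nabla u$ orthogonal to $n(y)$ is bounded by $|\np u|+Cr(|Lu|+|\Lb u|)$. Since $r^2=\ell\lambda$ and $\lambda<\ell<1$, a change of variables gives
\begin{equation}\label{boostnorm}
\iint_Ke(v_y)\le Cr^{-\nu}\iint_{K_y}e_{\ell,\lambda},\qquad\iint_K|v_y|^{p+1}=r^{-\nu}\iint_{K_y}|u|^{p+1}.
\end{equation}

{\bf Step 2: Averaging over the generators}. By \eqref{taylor}, a given point belongs to $K_y$ only for $y$ in a set of measure at most $Cr^{N-1}$. Note also that $r^{N-1-\nu}=(\ell\lambda)^a$. We integrate \eqref{boostnorm} over $E_\rho$, and we use \eqref{regpart} and Lemma \ref{lemlayer}. For $\lambda$ small, we get
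\[
\int_{E_\rho}\Big(\iint_Ke(v_y)\Big)dy\le C(\ell\lambda)^a\Big(\iint_{\mathcal Q(\ell,\lambda,\rho)}e_{\ell,\lambda}+C_{\ell,\rho}\Big)\le C\rho^{N-1}.
\]
For the potential term, we do better. We have $\mathcal Q(\ell,\lambda,\rho)\subset\mathcal Q(\ell_0,\lambda,\rho)$ and $|u|^{p+1}\le e_{\ell_0,\lambda}$, so we may apply Lemma \ref{lemlayer} with $\ell_0$ in place of $\ell$. This gives
\[
\int_{E_\rho}\Big(\iint_K|v_y|^{p+1}\Big)dy\le C\Big(\frac\ell{\ell_0}\Big)^a\rho^{N-1}.
\]
By Chebyshev's inequality, some $y\in E_\rho$ satisfies
\[
\iint_Ke(v_y)\le A\qquad\mbox{and}\qquad\iint_K|v_y|^{p+1}\le A\ell^a,
\]
where $A$ does not depend on $\ell$. For $\ell$ small, H\"older's inequality gives $\iint_Kv_y^2<\eps(A)$. Since $P_y$ is an initial point, this contradicts Proposition \ref{proplow}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A geometric argument for the absence of null pieces}\label{secgeo}
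%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
It remains to exclude a null piece whose generators all start at focal points. We first locate non-characteristic points by moving cones, and then we finish the proof of Theorem \ref{th1}.

\subsection{Non-characteristic points accumulate at initial points}
\begin{lem}[Moving cones]\label{lemcone}
If $(x_0,T(x_0))$ is an initial point, then $x_0$ belongs to the closure of $\RR$.
\end{lem}
\begin{proof}
Let $B$ be any closed ball centered at $x_0$. By \eqref{initial}, if $\theta<1$ is close to $1$, the function $T(x)+\theta|x-x_0|$ is larger than $T(x_0)$ on $\partial B$. Its minimum over $B$ is therefore attained at an interior point $x_\theta$. For $x\in B$, we get
\[
T(x)\ge T(x_\theta)+\theta|x_\theta-x_0|-\theta|x-x_0|\ge T(x_\theta)-\theta|x-x_\theta|.
\]
Thus $x_\theta\in\RR$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th1}}
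Part (A) was proved in Section \ref{subA}.

\medskip

\noindent{\it Proof of (B)}. Assume that $T$ is $C^1$ with $|\nabla T|=1$ near a point $y_0$. A $C^1$ solution of the eikonal equation has a locally Lipschitz gradient \cite{Fa,Ig}. Along an integral curve of $\nabla T$, the function $T$ increases at unit rate, so the curve is straight and carries a null segment.

Let $t_2=T(y_0)$, and rotate the axes so that $\nabla T(y_0)=e_N$. Near $y_0$, the set $\{T=t_2\}$ is the graph $\Sigma_0$ of a $C^{1,1}$ function $h_0$ over a closed ball. Its normal is $n=\nabla T$, and $T>t_2$ just above it. Define $X$ and $t_*$ by \eqref{defX}. Then $X$ is Lipschitz on $\Sigma_0\times[0,t_2]$, and $t_*<t_2$ on $\Sigma_0$.

\medskip

{\bf Step 1: Many generators start before focusing}. Let $x_0=X(y_0,t_*(y_0))$ and $d(x)=\dist(x,\Sigma_0)$. Since $T\ge t_2-d$, the point $y_0$ is a nearest point of $\Sigma_0$ to $x_0$. It is the only one, since another one would give a second null segment starting at $x_0$, against (A).

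Hence there is a neighborhood $\mathcal V$ of $x_0$ with the following property. For $x\in\mathcal V$, we have $0<d(x)<t_2$, every nearest point $y\in\Sigma_0$ is close to $y_0$, and $x=X(y,t_2-d(x))$. Consider the open set
\[
Z=\{x\in\mathcal V\;|\;T(x)>t_2-d(x)\}.
\]
Every point of $\mathcal V\setminus Z$ lies on a null segment. By (A), $Z$ contains $\RR\cap\mathcal V$. By Lemma \ref{lemcone}, $Z$ is therefore not empty.

Let $E_0\subset\Sigma_0$ be the set of nearest points of points of $Z$. It is $\sigma$-compact, and $Z\subset X(E_0\times[0,t_2])$. As $X$ is Lipschitz, $E_0$ has positive $(N-1)$-dimensional measure. Moreover, if $y\in E_0$ is nearest to $x\in Z$, then the definitions of $Z$ and $t_*$ give
\begin{equation}\label{strict}
t_2-t_*(y)<d(x).
\end{equation}

{\bf Step 2: Reduction to a $C^2$ hypersurface}. By Lemma \ref{lemlusin} in the Appendix, there is a $C^2$ function $h\ge h_0$ whose graph $\Sigma$ contains a subset $E_1\subset E_0$ of positive measure. Restricting $h$ to a small ball around a density point of $E_1$, we may assume that \eqref{hyp} holds.

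At a point $y\in E_1$, the surfaces $\Sigma$ and $\Sigma_0$ have the same normal, and hence the same value of $t_*$. Let $x\in Z$ have $y$ as a nearest point. Near $y$, the ball with center $x$ and radius $d(x)$ lies below $\Sigma_0$. It therefore lies below $\Sigma$, which it touches at $y$. Thus $d(x)\kappa(y)\le1$, and \eqref{strict} gives $(t_2-t_*(y))\kappa(y)<1$. This holds on a set of positive measure, in contradiction with Proposition \ref{propflat}.

\medskip

\noindent{\it Proof of (C)}. Let $x_0\in\RR$, and let $x_n\to x_0$ with $x_n\ne x_0$. If $x_n$ is initial, set $x_n'=x_n$. Otherwise, let $x_n'$ be the start of a maximal null segment through $x_n$. We have $x_n'\to x_0$, since otherwise a limit of these segments would be a null segment ending at $x_0$. By (A), $x_n'\ne x_0$. By Lemma \ref{lemcone}, each $x_n'$ is a limit of points of $\RR$. Hence $x_0$ is not isolated in $\RR$. The proof of Theorem \ref{th1} is complete. \qed

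%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of solutions with a light cone as a blow-up surface}\label{seccons}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section $N\ge3$, and we use $\nu\in[1,2)$ as the parameter, with $a$ and $p$ given by \eqref{defnu}. The range $1<\nu<2$ is exactly the range of powers in part (B) of Theorem \ref{th2}. We look for a solution of the form
\[
u=r^{-a}V(z),\qquad r=|x|,\qquad z=t/r<1.
\]
The equation becomes
\begin{equation}\label{ode}
(1-z^2)V''+(\nu-2)zV'=f(V),\qquad f(V)=|V|^{p-1}V-mV,\qquad m=a(N-2-a).
\end{equation}
The solutions which are regular on the backward cone $z=-1$ satisfy
\begin{equation}\label{volt}
V'(z)=(1-z)^{\frac\nu2-1}\int_0^1\big(\theta(1-z_\theta)\big)^{-\frac\nu2}f(V(z_\theta))\,d\theta,\qquad z_\theta=-1+\theta(z+1).
\end{equation}
Since $\nu<2$, a contraction argument gives, for each $b>0$, a unique solution $V_b$ of \eqref{volt} with $V_b(-1)=b$. It is analytic near $z=-1$ and depends continuously on $(b,\nu)$. Two values of $b$ give explicit solutions:\\
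- for $b_\infty=m^{1/(p-1)}$, the constant $V=b_\infty$;\\
- for $\kappa_0=(a(a+1))^{1/(p-1)}>b_\infty$, the function $V=\kappa_0(-z)^{-a}$, which blows up at $z=0$.

\medskip

We study $z>-1$ in Section \ref{subext} and $z<-1$ in Section \ref{subint}. The parameters are chosen in Section \ref{subshoot}.

\subsection{The exterior of the backward cone}\label{subext}
\begin{lem}[The threshold value]\label{lemext}
There is a continuous function $b^*(\nu)\in(b_\infty,\kappa_0)$ on $[1,2)$ such that:\\
(i) if $b_\infty\le b<b^*$, then $V_b$ is defined and bounded on $[-1,1)$;\\
(ii) if $b=b^*$, then $V_b$ is defined on $[-1,1)$, and $(1-z^2)^{\frac a2}V_b(z)\to\mu^{\frac1{p-1}}$ as $z\to1$, where $\mu=a(N-1-a)$.
\end{lem}
\begin{proof}
The function $f$ is nonnegative and increasing on $[b_\infty,\infty)$. By \eqref{volt}, for $b'>b\ge b_\infty$ and $z>-1$, the function $V_b$ is nondecreasing and $V_{b'}-V_b$ is positive and increasing. Set $z=\tanh\tau$ and $v=(\cosh\tau)^{-a}V$. Then
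\begin{gather}
V_{\tau\tau}+\nu\tanh\tau\,V_\tau=(\cosh\tau)^{-2}f(V),\label{odeV}\\
v_{\tau\tau}+(N-1)\tanh\tau\,v_\tau+\mu v=v^p.\label{odev}
\end{gather}
Among the pairs $(b,\nu)$ with $b\ge b_\infty$, let $\mathcal B$ be the set of those for which $V_b$ is bounded on $[-1,1)$. Let $\mathcal C$ be the set of those for which $V_b$ blows up at some $z<1$.

\medskip

{\bf Step 1: $\mathcal B$ and $\mathcal C$ are relatively open}. Integrating \eqref{volt}, we get
\[
V(z)=b+\int_{-1}^zk(z,s)f(V(s))\,ds,\qquad k(z,s)=(1-s^2)^{-\frac\nu2}\int_s^z(1-\sigma^2)^{\frac\nu2-1}d\sigma.
\]
The kernel is bounded by $C(1-s^2)^{-\nu/2}$, which is integrable on $(-1,1)$, locally uniformly in $\nu$. By Gronwall's lemma, $\mathcal B$ is open.

Next, suppose that $V$ exists on $[\tau_0,\tau_0+1]$ and that $V(\tau_0)\ge2b_\infty$. By \eqref{odeV}, the function $Y=(\cosh\tau_0)^{-a}V$ satisfies $Y_\tau\ge0$ and $Y_{\tau\tau}+2Y_\tau\ge Y^p/C$ on this interval. Such a function blows up in less than a unit of time if $Y(\tau_0)$ is large. We thus have the Keller--Osserman bound
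\begin{equation}\label{KO}
v(\tau_0)\le C\quad\mbox{whenever $V$ exists up to }\tau_0+1,
\end{equation}
with $C$ locally uniform in $\nu$. For a pair in $\mathcal C$, we have $v(\tau_0)>C$ at some $\tau_0$, and this persists for nearby pairs. Hence $\mathcal C$ is open.

\medskip

{\bf Step 2: The remaining solutions}. Let $(b,\nu)\notin\mathcal B\cup\mathcal C$. By \eqref{KO}, $v$ is global and bounded. For $\tau\ge0$, the energy $\frac12v_\tau^2+\frac\mu2v^2-\frac{v^{p+1}}{p+1}$ decreases at the rate $(N-1)\tanh\tau\,v_\tau^2$. Hence $v_\tau$ is bounded and square integrable. It follows that $v_\tau\to0$ and that $v$ tends to an equilibrium of \eqref{odev}, that is, to $0$ or to $\mu^{1/(p-1)}$.

Suppose that $v\to0$. The function $\zeta=V_\tau/V\ge0$ satisfies
\[
\zeta_\tau+\zeta^2+\nu\tanh\tau\,\zeta\le v^{p-1}.
\]
Thus $\zeta\to0$ and $v_\tau/v\to-a$. Then $v^{p-1}$ is integrable at infinity, and so is $\zeta$. This means that $V$ is bounded, which is excluded. Therefore $v\to\mu^{1/(p-1)}$.

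\medskip

{\bf Step 3: Uniqueness of the threshold}. Suppose that, for the same $\nu$, two values $b<b'$ are as in Step 2. The positive increasing function $Z=V_{b'}-V_b$ satisfies
\[
Z_{\tau\tau}+\nu\tanh\tau\,Z_\tau=(p\mu+o(1))Z\quad\mbox{as }\tau\to\infty.
\]
Hence $Z_\tau/Z$ tends to the positive root of $\zeta^2+\nu\zeta=p\mu$. Since $a^2+\nu a=\mu$, this root is larger than $a$. This contradicts $Z\le C(\cosh\tau)^a$.

For fixed $\nu$, monotonicity shows that $\mathcal B$ is an interval starting at $b_\infty$, and that $\mathcal C$ is a half-line containing $\kappa_0$. By Steps 1 and 3, exactly one value $b^*(\nu)$ lies between them. It is continuous in $\nu$, because $\mathcal B$ and $\mathcal C$ are open.
\end{proof}

\subsection{The interior of the backward cone}\label{subint}
For $z=-\cosh s$ with $s>0$, equation \eqref{ode} reads
\begin{equation}\label{odeint}
V_{ss}-(\nu-1)\coth s\,V_s+f(V)=0,\qquad V(0)=b,\quad V_s(0)=0.
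\end{equation}
The axis $r=0$ corresponds to $s=\infty$. The energy
\begin{equation}\label{defH}
H=\frac12V_s^2+\frac{|V|^{p+1}}{p+1}-\frac m2V^2\qquad\mbox{satisfies}\qquad H_s=(\nu-1)\coth s\,V_s^2\ge0.
\end{equation}
It grows at most exponentially, so $V_b$ is defined for all $s>0$.

\begin{lem}[Positive solutions are smooth on the axis]\label{lemint}
Let $1<\nu<2$ and $b>b_\infty$. If $V_b>0$ for all $s>0$, then $u$ extends to a positive $C^\infty$ solution in $\{t<-|x|\}$.
\end{lem}
\begin{proof}
The function $\zeta=V_s/V$ is defined for all $s>0$, and
\begin{equation}\label{ric}
\zeta_s=-\zeta^2+(\nu-1)\coth s\,\zeta+m-V^{p-1}.
\end{equation}
It is bounded on $[1,\infty)$. Indeed, large positive values decrease, and large negative values would lead to $-\infty$ in finite time. By \eqref{ric}, $\int_s^{s+1}V^{p-1}$ is then bounded, and so are $V$, $V_s$ and $H$. By \eqref{defH}, $V_s$ is square integrable. Hence $V_s\to0$, and $V$ tends to $0$ or to $b_\infty$.

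The potential in $H$ has its strict minimum over $(0,\infty)$ at $b_\infty$. Since $H$ is nondecreasing and $b\ne b_\infty$, the limit is $0$. The bounded function $\zeta$ then tends to a root of $\zeta^2-(\nu-1)\zeta-m$. These roots are $-a$ and $N-2-a>0$, so $\zeta\to-a$.

Write $u=|t|^{-a}U(y)$ with $y=r/|t|=1/\cosh s$, so that $U=y^{-a}V$. We have shown that $yU'/U\to0$ as $y\to0$. Hence $U+y|U'|=O(y^{-\eps})$ for every $\eps>0$. The equation for $U$ is
\[
\big(y^{N-1}(1-y^2)^{1-\frac\nu2}U'\big)'=y^{N-1}(1-y^2)^{-\frac\nu2}\big(a(a+1)U-U^p\big).
\]
As $N\ge3$, we may integrate from $0$, and we get $U'=O(y^{1-p\eps})$. So $U$ is $C^1$ up to $0$, with $U'(0)=0$. Moreover $U(0)>0$, since otherwise Gronwall's lemma would give $U\equiv0$. Near the origin of $\R^N$, $U(|x|)$ is thus a positive $C^1$ weak solution of a semilinear elliptic equation with smooth coefficients. It is therefore smooth.
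\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th2}}\label{subshoot}
Let $\mathcal O$ be the set of pairs $(b,\nu)$, with $b>b_\infty$ and $1\le\nu<2$, for which $V_b$ vanishes at some $s>0$. On $\mathcal O$, let $j(b,\nu)$ be the number of zeros of $V_b-b_\infty$ before the first zero of $V_b$. By uniqueness for \eqref{odeint}, the zeros of $V_b$ and of $V_b-b_\infty$ are simple. Hence $\mathcal O$ is relatively open, and $j$ is finite and locally constant on it. In particular, $j$ is constant along any arc contained in $\mathcal O$.

\medskip

\noindent(A) For $\nu=1$, equation \eqref{odeint} is autonomous, $m=a^2$, and $\frac{p+1}2m=\kappa_0^{p-1}$. Since $b_\infty<b^*(1)<\kappa_0$, the solution with $b=b^*(1)$ has $H<0$ and is not constant. It is thus positive and periodic, and it crosses $b_\infty$ infinitely often.

By continuity of $b^*$, for any integer $J$ and for $\nu$ close enough to $1$, the solution $V_{b^*(\nu)}$ crosses $b_\infty$ at least $J$ times while it is positive. Therefore no arc $\{(b^*(\nu),\nu)\;|\;1<\nu<1+\eps\}$ is contained in $\mathcal O$. We obtain a sequence $\nu_k>1$ with $\nu_k\to1$ and $(b^*(\nu_k),\nu_k)\notin\mathcal O$. The corresponding powers satisfy $p_k>p_S$ and $p_k\to p_S$.

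By Lemmas \ref{lemext} and \ref{lemint}, and by analyticity at $z=-1$, the function $u=r^{-a}V_{b^*}(t/r)$ is a positive $C^\infty$ solution in $\{t<|x|\}$. Item (ii) of Lemma \ref{lemext} is exactly \eqref{nullrate}.

\medskip

\noindent(B) Fix $\nu\in(1,2)$. As $b\to b_\infty$, the function $(V_b-b_\infty)/(b-b_\infty)$ converges locally uniformly to a nonzero solution of
\[
Z_{ss}-(\nu-1)\coth s\,Z_s+(p-1)mZ=0.
\]
This solution changes sign infinitely often, because $4(p-1)m=4(N-3+\nu)>(\nu-1)^2$. As in (A), the arc $\{(b,\nu)\;|\;b_\infty<b<b^*(\nu)\}$ cannot be contained in $\mathcal O$. We pick a point of this arc outside $\mathcal O$, and we apply Lemma \ref{lemint} and item (i) of Lemma \ref{lemext}.

\medskip

In both cases $u(0,t)=U(0)|t|^{-a}$ with $U(0)>0$. The proof of Theorem \ref{th2} is complete. \qed

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A one-sided Lusin approximation}
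%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We prove here the approximation result used in Section \ref{secgeo}.

\begin{lem}[Approximation from above]\label{lemlusin}
Let $h_0$ be a $C^{1,1}$ function on a ball $B\subset\R^{N-1}$, and let $E_0\subset B$ have positive measure. Then there is a $C^2$ function $h\ge h_0$ on $B$ which equals $h_0$ on a subset of $E_0$ of positive measure.
\end{lem}
\begin{proof}
By Whitney's theorem \cite[3.1.15]{Fe}, a $C^{1,1}$ function agrees with a $C^2$ function outside a set of arbitrarily small measure. So there is $h_1\in C^2(\R^{N-1})$ which equals $h_0$ on a subset $E'\subset E_0$ of positive measure.

At almost every $y\in E'$, the function $h_0-h_1$ is twice differentiable, and its first and second derivatives vanish. Thus $(h_0-h_1)(x)=o(|x-y|^2)$. By Egorov's theorem, this holds uniformly for $y$ in a compact set $E_1\subset E'$ of positive measure. With $d=\dist(\cdot,E_1)$, we get $|h_0-h_1|\le\omega(d)d^2$ on $B$, where $\omega$ is bounded and nondecreasing, and $\omega(0^+)=0$.

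Let $(\varphi_i)$ be a Whitney partition of unity of the complement of $E_1$, associated with cubes of side $l_i$. For $C$ large, the function
\[
h=h_1+C\sum_i\omega(Cl_i)\,l_i^2\,\varphi_i
\]
satisfies $h\ge h_0$ on $B$. The sum and its derivatives of order $1$ and $2$ are $o(d^2)$, $o(d)$ and $o(1)$ near $E_1$. Hence $h$ is $C^2$, and $h=h_0$ on $E_1$.
\end{proof}

\end{document}
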